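\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{On varieties with strictly nef anticanonical divisors in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{exa}[prop]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
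\newcommand{\dv}{\operatorname{div}}

\begin{document}

\maketitle

\begin{abstract}
We show that a strictly nef anti-log canonical divisor is big, in every dimension and characteristic and for arbitrary singularities. It is ample if the singularities are mild. In particular the conjectures of Campana--Peternell and Serrano hold in every characteristic.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Our ground field $\Bbbk$ is algebraically closed, of arbitrary characteristic.

We ask whether the ampleness of an anticanonical divisor can be tested on one curve at a time. For a general divisor, Kleiman's criterion also involves limits of curves, and Mumford's ruled surface (\cite{Ha70}, Example I.10.6) shows that these cannot be omitted.

\begin{defn}
A $\Q$-Cartier divisor on a projective variety is \textit{strictly nef} if it has positive degree on every curve.
\end{defn}

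Campana and Peternell \cite{CP91} conjectured that a smooth projective variety with strictly nef $-K_X$ is Fano. More generally, Serrano \cite{Serrano} asked whether $K_X+tL$ is ample whenever $L$ is a strictly nef Cartier divisor and $t>\dim X+1$. The closest earlier results are the following.

\begin{thm}
Let $(X,\Delta)$ be a projective pair with strictly nef $-(K_X+\Delta)$. This divisor is ample in each of the following cases.
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item \textup{\cite{Maeda}, \cite{Serrano}} $\Bbbk=\mathbb C$, $\Delta=0$, and $X$ is smooth of dimension $\le3$.
\item \textup{\cite{Uehara}} $\Bbbk=\mathbb C$, $\Delta=0$, and $X$ is a canonical 3-fold.
\item \textup{\cite{LOWYZ}, \cite{Liu}} $\Bbbk=\mathbb C$, $\dim X=3$, and the pair is klt or $\Delta=0$.
\item \textup{\cite{CTX}} The pair is strongly $F$-regular and $-(K_X+\Delta)$ is big.
\end{enumerate}
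\end{thm}

Complex klt pairs as above are rationally connected \cite{LOWYZ}, and \cite{Liu} contains partial results on smooth 4-folds. The recent preprint \cite{OA2} treats nef divisors $K_X+\Delta+L$ on klt pairs of any dimension, but it assumes characteristic $0$ and that $K_X+\Delta$ is pseudo-effective.

\begin{defn}\label{mild}
A pair $(X,\Delta)$ is \textit{mild} along a subvariety $V$ if its localization at the generic point of $V$ satisfies one of the following conditions.
\renewcommand{\labelenumi}{(\alph{enumi})}
\begin{enumerate}
\item $\operatorname{char}\Bbbk=0$ and it is log canonical.
\item $\operatorname{char}\Bbbk>0$ and it is $F$-pure.
\item $\operatorname{char}\Bbbk>0$, it is klt, and it has a log resolution.
\end{enumerate}
\end{defn}

\noindent
\textbf{Main Theorem (see Theorem \ref{main}).} {\itshape Let $(X,\Delta)$ be a projective pair with strictly nef $-(K_X+\Delta)$. Then $-(K_X+\Delta)$ is big. It is ample if $(X,\Delta)$ is mild along every subvariety of dimension $\ge2$.}\\

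Thus, in every characteristic, ampleness holds for all smooth varieties and for all 3-fold pairs with coefficients $\le1$. It also holds for all klt pairs of dimension $\le5$, since excellent schemes of dimension $\le3$ have log resolutions (\cite{CoP}, \cite{CJS}). The condition in dimension $2$ cannot be dropped (Example \ref{example}). We do not settle all log canonical pairs in positive characteristic: along a subvariety where the pair is not $F$-pure, we need it to be klt and to have a resolution.

The main step is the following numerical statement.

\begin{thm}[=Theorem \ref{num}]\label{intro-num}
Let $X$ be a normal projective variety of dimension $n$, $A$ an ample divisor, and $L$ a strictly nef divisor of numerical dimension $\nu<n$. Then $K_X\cdot L^\nu\cdot A^{n-\nu-1}>0$.
\end{thm}

In \S1 we bound Seshadri constants from below. The scheme of the proof is that of Ein--K\"uchle--Lazarsfeld \cite{EKL} (see also \cite{HJL}, \S5), but a Wronskian replaces their differentiation in a parameter, which fails in positive characteristic. In \S2 we bound Seshadri constants from above on a $\mathbb P^1$-bundle over $X\times X$. This bundle, the determinant vanishing along the diagonal, and the rescaling of $L+\delta A$ to bounded volume are ideas of OpenAI (\cite{OA1}, \cite{OA2}). Versions with ordinary jets are due to Cao--P\u{a}un and Hu--Ji--Liu (see \cite{HJL}, \cite{Survey}). Those works are in characteristic $0$, and we use none of their results. In \S3 we compare the two bounds and prove Theorem \ref{intro-num}, without the minimal model program. The Main Theorem is deduced in \S4. Our uses of Frobenius follow \cite{Schwede} and \cite{CTX}.\\

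\noindent
\textit{Notation and Convention.}

\noindent
(i) A pair consists of a normal variety $X$ and a $\Q$-divisor $\Delta\ge0$ with $K_X+\Delta$ $\Q$-Cartier. It is $F$-pure if $\cO_X\to F^e_*\cO_X(\lfloor(p^e-1)\Delta\rfloor)$ splits locally for all $e$ (\cite{HW}). A divisor is $\Q$-effective if it is $\Q$-linearly equivalent to an effective one. Pull-backs of $\Q$-Cartier divisors keep their names, and $\bar V$ is the normalization of $V$.

\noindent
(ii) For $L$ nef and $A$ ample on a projective variety $W$ of dimension $d$, put $\nu(L,W)=\max\{j: L^jA^{d-j}>0\}$. It does not change under surjective pull-back and does not increase under restriction.

\noindent
(iii) For $P$ ample, $\eps(P;x)=\inf_{C\ni x}P\cdot C/\mult_xC$ is the Seshadri constant. If $\eps(P;x)>\alpha$, then $H^0(kP)\to\cO_x/\fm_x^{\alpha k+1}$ is surjective for large divisible $k$. On the smooth locus the condition $\eps(P;x)>1$ is open, and it implies $\mult_xG\le G\cdot P^{n-1}$ for every effective Weil divisor $G$. Siu's inequality says that $P-M$ is big if $P,M$ are nef and $P^n>nP^{n-1}M$. The proofs in \cite{Laz}, \S5.1 and Theorem 2.2.15, work in every characteristic.

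\noindent
(iv) Theorem \ref{intro-num} is unaffected by extending $\Bbbk$, so we assume $\Bbbk$ uncountable whenever very general points occur. A \textit{covering family} is a flat family $Y\subset X\times T$ of subvarieties over a variety $T$ with $Y\to X$ dominant. Its members are called \textit{covering}. Every subvariety through a very general point is covering.

\section{Proof of the lower bound for Seshadri constants}

In this section $X$ is a normal projective variety of dimension $n$ and $P$ is an ample $\Q$-divisor.

Let $M$ be a Cartier divisor and $\rho=\rho(a)=\binom{a+n}{n}$. On the smooth locus, the bundle of $a$-jets of $M$ is filtered by the bundles $M\otimes\operatorname{Sym}^j\Omega_X$, $j\le a$. The determinant of the jets of $s_1,\dots,s_\rho\in H^0(M)$ is therefore a section
\[ w\in H^0\Bigl(X,\rho\bigl(M+\tfrac{a}{n+1}K_X\bigr)\Bigr), \]
their \textit{Wronskian}. It is nonzero at a smooth point $y$ exactly when the $s_i$ give a basis of $\cO_y/\fm_y^{a+1}$. Its entries are Hasse derivatives of order $\le a$, so at every smooth point $x$
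\begin{equation}\label{wr}
\mult_xw\ge\sum_i\max\{\mult_xs_i-a,0\}.
\end{equation}

\begin{lem}\label{diff}
Let $y$ be a smooth point with $\eps(P;y)>1$. Let $0\le D\sim_\Q P$ and $\beta=1+\mult_yD$. Then there is an effective $G\sim_\Q\beta(3P+\frac2{n+1}K_X)$ not containing $y$ such that
\[ \mult_xG\ge2^{-n}(\mult_xD-2\beta) \]
for every smooth point $x$.
\end{lem}

\begin{proof}
Take $k$ large and divisible. Write $kD=\dv(s)$, $a=2\beta k$ and $a'=a-\mult_ys\ge a/2$. Choose sections $u_i$ of $(3\beta-1)kP$ giving a basis of $\cO_y/\fm_y^{a'+1}$. There are $\rho(a')\ge2^{-n}\rho(a)$ of them, and the $su_i$ are independent in $\cO_y/\fm_y^{a+1}$. Complete the $su_i$ to a basis by sections of $3\beta kP$, and let $w$ be the Wronskian. By (\ref{wr}), $G=\dv(w)/(k\rho(a))$ has the required properties.
\end{proof}

\begin{lem}\label{general}
A very general point $x\in X$ has the following property. For every ample $P$, every effective Weil $\Q$-divisor $G$ and every rational $t$ with $tP^n>nG\cdot P^{n-1}$, some effective $D\sim_\Q tP$ coincides with $G$ near $x$.
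\end{lem}

\begin{proof}
By \cite{dJ} there is a generically finite surjection $\pi:Y\to X$ with $Y$ smooth and projective. The augmented base locus of a big $\Q$-divisor on $Y$ depends only on its numerical class, so there are countably many such loci. For very general $x$, the set $\Sigma=\pi^{-1}(x)$ is finite and misses all of them. So every big $\Q$-divisor on $Y$ is $\Q$-linearly equivalent to an effective one missing $\Sigma$.

Pulling back $G$ in codimension one gives $G'\ge0$ with $\pi_*G'=(\deg\pi)G$. Take a small effective ample $\Q$-divisor $H$ and an effective $G''\sim_\Q G'+H$, both missing $\Sigma$. Let $\mu:Y'\to Y$ resolve the pencil spanned by multiples of $G'+H$ and $G''$. Then $\mu^*(G'+H)=M+E$, where $M$ is effective and nef and $E\ge0$ lies over $G''$. By Siu's inequality $tP-M$ is big. Hence $tP-\mu_*M\sim_\Q R\ge0$ with $R$ missing $\Sigma$. Put $D=\pi_*(\mu_*M+R)/\deg\pi$.
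\end{proof}

\begin{prop}\label{lower}
There is $c_n>0$, depending only on $n$, with the following property. Assume that $K_X\cdot P^{n-1}\le P^n$, that $x$ is very general, and that $P^d\cdot W\ge1$ for every subvariety $W\ni x$ of dimension $d>0$. Then $\eps(P;x)\ge c_n$.
\end{prop}

\begin{proof}
We may suppose $\eps(P;x)<1$. Multiply $P$ by a rational number $>1$ so that $1<\eps(P;x)<2$. It suffices to find $W\ni x$ of positive dimension whose degree for the new $P$ is bounded in terms of $n$, because this bounds the multiplier.

Let $B(m)$ be the intersection of all effective $D\sim_\Q P$ with $\mult_xD\ge m$, or $X$ if there are none. These closed sets increase with $m$. Since $\eps(P;x)<2$, the set $B(2)$ contains a curve through $x$. Put $\gamma=2+9n2^n$.\\

\underline{Claim.} Let $m\ge2$ and let $W\subset B(m)$ be a subvariety through $x$. If $0\le D\sim_\Q P$ and $\mult_xD\ge\gamma m$, then $\mult_WD\ge1$.\\

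\noindent\textit{Proof of the claim}. Otherwise apply Lemma \ref{diff} at a general $y\in W$, where $\beta\le2$. The resulting $G$ does not contain $W$, and $G\cdot P^{n-1}\le8P^n$. By Lemma \ref{general}, some effective $D'\sim_\Q P$ agrees with $G/(9n)$ near $x$. Then $\mult_xD'\ge m$ and $W\not\subset D'$, contradicting $W\subset B(m)$.\\

Choose components $W_0\subset\dots\subset W_n$ of $B(2),\dots,B(2\gamma^n)$ through $x$, with $\dim W_0>0$. Then $W_{i-1}=W_i$ for some $i$. Call it $W$, and put $m=2\gamma^i$, $d=\dim W$, $c=n-d$. If $W=X$, no divisor has multiplicity $\ge m$ at $x$, so $P^n\le m^n$.

Assume $c>0$, and let $(\cO,\fn)$ be the local ring of $X$ along $W$. By the claim, some sections $s_1,s_2,\dots$ of a very ample multiple $k_0P$ generate an $\fn$-primary ideal $\fa\subset\fn^{k_0}$. Choose sections $g_j$ of a fixed multiple of $k_0P$ generating the successive quotients of a composition series of $\cO/\fa$.

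Let $k=lk_0\gg0$. Order the products $s^\alpha g_j$ with $|\alpha|<l$ by $|\alpha|$, then by $\alpha$, then by $j$. They generate a filtration of $\cO/\fn^k$ with quotients of length $\le1$. Discarding the redundant ones leaves at least $k^c/c!$ elements, which generate the steps of a composition series. After multiplication by sections not vanishing on $W$, they lie in $H^0(2kP)$. Their products with lifts of a basis of $H^0(W,kP)$ are linearly independent modulo $\fn^k$. So the image of $H^0(3kP)$ in $\cO/\fn^k$ has dimension at least
\[ (1+o(1))\,\frac{k^n}{c!\,d!}\,P^d\cdot W. \]
By the claim, every section with multiplicity $\ge3km$ at $x$ is in the kernel. So this dimension is at most $(1+o(1))(3km)^n/n!$. Hence $P^d\cdot W\le(3m)^n$.
\end{proof}

\begin{cor}\label{asym}
Let $L$ be nef, $A$ ample and $\nu=\nu(L,X)$. Assume that $\nu=n$ or $K_X\cdot L^\nu A^{n-\nu-1}\le0$. Then there is $C>0$ such that every $P=rL+\delta A$ with $r,\delta\in\Q_{>0}$ satisfies
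\[ K_X\cdot P^{n-1}\le\frac CrP^n,\qquad
\eps(P;x)\ge c_n\min\Bigl\{\frac rC,\ \inf_{W\ni x}(P^{\dim W}\cdot W)^{1/\dim W}\Bigr\} \]
for very general $x$.
\end{cor}

\begin{proof}
We have $K_X\cdot L^jA^{n-1-j}\le0$ for $j\ge\nu$, and $L^{j+1}A^{n-1-j}>0$ for $j<\nu$. So there is $C$ with $K_X\cdot L^jA^{n-1-j}\le CL^{j+1}A^{n-1-j}$ for all $j$. Expanding $P^{n-1}$ gives the first inequality. The second is Proposition \ref{lower} applied to rational multiples of $P$.
\end{proof}

\section{Proof of the upper bound for Seshadri constants}

Let $L$ be a nef Cartier divisor on a normal projective variety $X$ of dimension $n\ge1$. Put
\[ \pi:Z=\mathbb P(L_1\oplus L_2)\to X\times X,\qquad N=\dim Z=2n+1. \]
Here and below $L_i,P_i,A_i,K_i$ are pulled back from the $i$-th factor, and $p_i:Z\to X$ are the projections. The tautological divisor $\xi$ is nef. There are disjoint sections $D_i\sim\xi-L_i$, and
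\[ K_Z\sim K_1+K_2-D_1-D_2. \]
The complement $Z^\circ$ of $D_1\cup D_2$ is a $\mathbb G_m$-torsor over $X\times X$. The identity of $L$ gives a section $\sigma\cong X$ of $Z^\circ$ over the diagonal, with $\xi|_\sigma\sim L$.

\begin{prop}\label{upper}
For every $v\ge1$ there is $\kappa=\kappa(n,v)>0$ with the following property. Let $r>1$ be rational and let $P$ be an ample $\Q$-divisor with $P-rL$ nef. Assume that $P^n\le v$, that $K_X\cdot P^{n-1}\le\kappa$, and that $\eps(P;x)>1$ for general $x$. Then the ample divisor $\cP=P_1+P_2+r\xi$ has $\eps(\cP;z)\le1/\kappa$ at every smooth point $z$.
\end{prop}

\begin{proof}
We shall choose a rational $\kappa\le1$. Let $x$ be a smooth point with $\eps(P;x)>1$, and let $z_0\in\sigma$ lie over $(x,x)$. A curve through $z_0$ is either a fibre of $\pi$ or is mapped by some $p_i$ onto a curve through $x$. Hence $\eps(\cP;z_0)>1$.\\

\underline{Claim.} There are $C,\gamma>0$, depending only on $n$ and $v$, such that for large divisible $k$ and every $b$, the image of $H^0(k\cP)$ in $\cO_{z_0}/\fm_{z_0}^{b+1}$ has dimension at most $\rho(2Ck)+(1-\gamma)\rho(b)$. Here $\rho(b)=\binom{b+N}{N}$.\\

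\noindent\textit{Proof of the claim}. Let $0\le D\sim_\Q\cP$ and $\beta=1+\mult_\sigma D$. Lemma \ref{diff}, applied at a general point of $\sigma$, gives a divisor $G\not\supset\sigma$. Its restriction to the smooth locus of $\sigma$ has class $\beta(6P+3rL+\frac4{N+1}K_X)$. Therefore
\[ \mult_{z_0}G\le G|_\sigma\cdot P^{n-1}\le10v\beta, \]
and $\mult_{z_0}D\le C\beta$ for any integer $C\ge2+2^N\cdot10v$.

So a section of $k\cP$ of order $j\ge2Ck$ at $z_0$ has order $\ge j/(2C)$ along $\sigma$. Take local coordinates of which the first $n+1$ define $\sigma$. The leading form of the section contains no monomial of degree $<j/(2C)$ in these $n+1$ coordinates. For large $j$, such monomials make up at least a fixed proportion $\gamma\in(0,1)$ of all monomials of degree $j$. This proves the claim.\\

Fix a rational $\theta>0$ with $(1-\gamma)(1+\theta)^N\le1-\gamma/2$. Choose $\kappa$ so small that
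\[ (2C\kappa)^N<\gamma/4,\qquad(2v+1)\kappa<\theta\gamma/4. \]
Suppose that $\eps(\cP;z)>1/\kappa$, and put $a=k/\kappa$ with $k$ large and divisible. Since $H^0(k\cP)$ is spanned by $\mathbb G_m$-eigenvectors, some $\rho(a)$ eigenvectors have a nonzero Wronskian $w$. Put $G=\dv(w)/(a\rho(a))$.

By the claim with $b=(1+\theta)a$, the span of these eigenvectors has a subspace of dimension $\ge\gamma\rho(a)/4$ vanishing to order $>b$ at $z_0$. Changing the basis and using (\ref{wr}), we obtain
\begin{equation}\label{big-mult}
\mult_{z_0}G\ge\theta\gamma/4
\end{equation}
for every $x$ as above.

On the other hand $G$ is $\mathbb G_m$-invariant, of class $\kappa\cP+\frac1{N+1}K_Z$. So
\[ G+\tfrac1{N+1}(D_1+D_2)=\pi^*G_0+\alpha_1D_1+\alpha_2D_2 \]
with $G_0\ge0$ and $\alpha_i\ge0$. Comparing classes gives $\alpha_1+\alpha_2=\kappa r$ and
\[ G_0\sim_\Q\kappa(P_1+P_2)+\tfrac1{N+1}(K_1+K_2)+\alpha_1L_1+\alpha_2L_2. \]
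For general $x$ we may restrict $G_0$ to $X\times\{x\}$, and then
\[ \mult_{z_0}G\le\bigl(\kappa P+\tfrac1{N+1}K_X+\alpha_1L\bigr)\cdot P^{n-1}\le(2v+1)\kappa. \]
This contradicts (\ref{big-mult}).
\end{proof}

\section{Proof of $\boldsymbol{K_X\cdot L^\nu\cdot A^{n-\nu-1}>0}$}

We begin with three lemmas on nef divisors. The letter $A$ always denotes an ample Cartier divisor, and $n=\dim X$.

\begin{lem}\label{nu}
\textup{(i)} Let $W\to V$ be a surjection of projective varieties and $F$ a component of a general fibre. If $L$ is nef on $V$ and $M$ is nef on $W$, then $\nu(L+M,W)\ge\nu(L,V)+\nu(M,F)$.

\textup{(ii)} Let $L,M_1,\dots,M_l$ be nef on $X$ with $\nu(L+M_i,X)=\nu(L,X)=\nu$ for all $i$. Then $\nu(L+\sum M_i,X)=\nu$.
\end{lem}

\begin{proof}
(i) Put $i=\nu(L,V)$ and $j=\nu(M,F)$. The number $L^iA_V^{\dim V-i}M^jA_W^{\dim F-j}$ is positive, and it remains so when $A_V$ is replaced by $A_W$.

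(ii) As $\delta\to0$ we have $M_i\cdot(L+\delta A)^{n-1}=O(\delta^{n-\nu})$, while $(L+\delta A)^n$ has order exactly $\delta^{n-\nu}$. By Siu's inequality, $cL-M_i$ is pseudo-effective for some $c$. Hence $(L+\sum M_i+\delta A)^n\le((1+lc)L+\delta A)^n=O(\delta^{n-\nu})$.
\end{proof}

\begin{lem}\textbf{\textup{(cf. \cite{CTX})}}\label{infty}
Let $L$ be strictly nef on a projective variety $X$. For every point $x$ and every $\delta>0$, we have $\eps(RL+\delta A;x)\to\infty$ as $R\to\infty$.
\end{lem}

\begin{proof}
Fix $m$. Since $(RL+\delta A)^n\to\infty$, some $k(RL+\delta A)$ has a nonzero section in $\fm_x^{mk}$. This gives the bound $m$ for curves outside its zero locus. For the other curves, apply induction on the dimension to the components of that locus.
\end{proof}

\begin{defn}
Let $L$ be nef on a normal projective variety. A Weil $\Q$-divisor $D$ is \textit{$L$-small} if, for every rational $\delta>0$, the divisor $RL+\delta A-D$ is $\Q$-effective for some $R\ge0$.
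\end{defn}

This does not depend on $A$. Sums of $L$-small divisors are $L$-small, and so is every divisor below an $L$-small one.

\begin{lem}\label{small}
Assume $\nu=\nu(L,X)<n$. Let $D$ be a Weil divisor such that $-D$ is $L$-small and $D\cdot L^\nu A^{n-\nu-1}\le0$. Then $D$ is $L$-small.
\end{lem}

\begin{proof}
Fix $\delta>0$, and $c>0$ with $\cO(D+cA)$ globally generated. For small $\eta>0$ take an effective $E\sim_\Q D+\eta A+R_0L$, and an effective $E'\sim D+cA$ having no common component with $E$. Put $Q=RL+\delta A$. Fix a divisible $m_0$, and let $m=lm_0$.

The divisor $T=m_0(E'-E)$ is Cartier. Let $E_0$ be the subscheme defined by $\cO(-m_0E)$. For $0\le j<l$ there is an injection
\[ H^0(mQ-jm_0E)/H^0(mQ-(j+1)m_0E)\hookrightarrow H^0(E_0,mQ+jT). \]
As $mcA-jT$ is base point free, the target has dimension at most $h^0(E_0,m(Q+cA))$. Summing over $j$ and letting $l\to\infty$, we see that $Q-E$ is $\Q$-effective provided that
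\[ Q^n>n(Q+cA)^{n-1}\cdot E. \]
Both sides are polynomials in $R$ of degree $\le\nu$. The coefficient of $R^\nu$ is positive and independent of $\eta$ on the left, and is $O(\eta)$ on the right. So the inequality holds for small $\eta$ and large $R$. Then $Q-D\sim_\Q(Q-E)+\eta A+R_0L$ is $\Q$-effective.
\end{proof}

Next we need adjunction to subvarieties. For a $\Q$-Cartier $\mathbb Q$-divisor $D$, or a real combination of such, we write $K_{\bar V}\preceq D$ if $D|_{\bar V}-K_{\bar V}$ has nonnegative intersection with any $\dim V-1$ nef divisors.

\begin{prop}\textbf{\textup{(\cite{FH}, Theorem 1.2)}}\label{FH}
Let $V$ be a log canonical centre of a projective pair $(X,\Delta)$ in characteristic $0$; the pair need only be log canonical at the generic point of $V$. Then $(K_X+\Delta)|_{\bar V}-K_{\bar V}$ is equivalent to the sum of an effective divisor and the birational push-forward of a nef divisor. In particular $K_{\bar V}\preceq K_X+\Delta$.
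\end{prop}

\begin{lem}\label{adj}
Let $(X,\Delta)$ be a projective pair satisfying \textup{(a)} or \textup{(b)} of Definition \ref{mild} along $V\subsetneq X$, and let $(\cO,\fn)$ be the local ring along $V$. Suppose that some sections of a Cartier divisor $M$ generate an $\fn$-primary ideal $\fa\subset\fn^j$. Then $K_{\bar V}\preceq K_X+\Delta+tM$ for some $t\ge0$. If $\cO$ is regular of dimension $c$, we can take $t\le c/j$.
\end{lem}

\begin{proof}
In characteristic $0$ let $t$ be the log canonical threshold of $\fa$. If $\cO$ is regular, blowing up $\fn$ shows that $t\le c/j$. For $l>t$ general members $G_i$ of our linear system, $V$ is a log canonical centre of $\Delta+\frac tl\sum G_i$. Apply Proposition \ref{FH}.

In characteristic $p$, let $m(K_X+\Delta)$ be Cartier. Fix an ample $H$ such that $\mathcal I_V(H)$ and the sheaves $\cO(H-\lfloor i(K_X+\Delta)\rfloor)$, $0\le i<m$, are globally generated, and such that $\cO_{\bar V}(-H)$ embeds in $\cO_V$. For $q=p^e$ write $q-1=ml+i$. By duality for Frobenius, the sections of $\cO(H-\lfloor i(K_X+\Delta)\rfloor)$ give maps
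\[ \phi:F^e_*\cO_X(-ml(K_X+\Delta)-H)\to\cO_X. \]
By $F$-purity one of them is surjective at the generic point of $V$.

Choose a monomial $u$ of maximal degree $t_e$ in the given sections of $M$ such that $\phi(u\,\cdot)$ is still surjective there. If $\fn$ has $c$ generators, then $\phi(\fn^{cq})\subset\fn$, so $t_e\le cq/j$. Next choose a monomial $g$ of maximal degree $h$ in the sections of $\mathcal I_V(H)$ such that $\phi(ug\,\cdot)$ is surjective there. Since $\phi(u\fa)\subset\fn$ and $\fa$ contains a power of $\fn$, the degree $h$ is bounded independently of $e$.

By maximality $\phi(ug\fn)\subset\fn$. So $\phi(ug\,\cdot)$ induces a nonzero map on $V$, and hence a nonzero map $F^e_*\cO_{\bar V}(-G)\to\cO_{\bar V}$, where
\[ G=ml(K_X+\Delta)+t_eM+(h+2)H. \]
By duality, $G|_{\bar V}-(q-1)K_{\bar V}$ has a nonzero section. Divide by $q$, and let $t$ be a limit point of $t_e/q$.
\end{proof}

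\begin{lem}\label{family}
Let $X$ be normal and projective. Let $f:Y\to T$ be a covering family of $d$-dimensional subvarieties $F$, with $0<d<n=\dim Y$, and let $v$ be a positive integer. There is a constant $C$ with the following property. If $(X,\Delta)$ is a pair, and $P$ is ample with $P^d\cdot F\le v$ and $\eps(P;x)>1$ for general $x$, then $K_{\bar F}\preceq K_X+\Delta+CP$ for general $F$.
\end{lem}

\begin{proof}
Put $c=n-d=\dim T$. For a general member $F=f^{-1}(t_0)$, let $(\cO,\fn)$ and $(\cO',\fn')$ be the local rings of $X$ and $Y$ along $F$. They are regular, $\cO\to\cO'$ is faithfully flat, and $\fn'^e\subset\fn\cO'$ for some $e$ depending only on the family. Thus $\fn'^{ej}\cap\cO\subset\fn^j$.

Take $k$ large and divisible, and then $t_0$ general. Put $U=H^0(X,kP)$ and $U_j=U\cap\fn'^j$. Let $\tau_1,\dots,\tau_c$ be parameters at $t_0$. Taking leading forms embeds $U_j/U_{j+1}$ in $H^0(F,kP)\otimes\Bbbk[\tau]_j$. Let $G_j\subset\Bbbk(F)[\tau]_j$ be the $\Bbbk(F)$-span of the image. Projecting to $\dim G_j$ suitable coordinates gives $\dim U_j/U_{j+1}\le2vk^d\dim G_j$. The sections in $U_{ek}$ vanish to order $k$ at a general point of $F$, where $U$ separates $k$-jets. Hence
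\begin{equation}\label{count}
\sum_{j<ek}\dim G_j\ge\frac{k^c}{2v\,n!}.
\end{equation}

The space $\bigoplus_{j<ek}G_j$ is stable under Hasse derivatives in $\tau$. Indeed, near the general point $t_0$ the spaces $U_j$ form subbundles of $U\otimes\cO_T$. So $s\in U_j$ extends to $s_t=\sum g_i(t)s_i$, with $s_i\in U$, vanishing to order $j$ along the graph of $f$. In formal coordinates $(w,\tau)$ at a general point of $F$, with $t_0=0$, we have
\[ s_t=\sum_{|\alpha|\ge j}c_\alpha(w,t)(\tau-t)^\alpha. \]
Then $\partial_t^{(\beta)}s_t|_{t=0}$ lies in $U_{j-|\beta|}$. Its part of degree $j-|\beta|$ is $\pm\partial_\tau^{(\beta)}$ of the leading form of $s$.

Put $\eta=1/(3v\,n!\,e^{c-1})$ and $h=\eta k$. Suppose that the forms in the $G_j$ with $h\le j<ek$ have a common zero in $\mathbb P^{c-1}$. After extending scalars and changing coordinates, it is $(1:0:\dots:0)$. Differentiating in $\tau_2,\dots,\tau_c$ shows that every form in $\bigoplus_{j<ek}G_j$ has degree $<h$ in $\tau_1$. So this space has dimension at most $h(ek)^{c-1}$, contradicting (\ref{count}).

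Thus $U_h$ generates an $\fn'$-primary ideal of $\cO'$, and hence an $\fn$-primary ideal of $\cO$ contained in $\fn^{h/e}$. A general $F$ is not contained in $\Delta$, so Lemma \ref{adj} applies with $M=kP$. We may take $C=ce/\eta$.
\end{proof}

\begin{thm}\label{num}
Let $L$ be a strictly nef divisor on a normal projective variety $X$ with $\nu=\nu(L,X)<n$. Then $K_X\cdot L^\nu A^{n-\nu-1}>0$.
\end{thm}

\begin{proof}
We may assume that $L$ is Cartier. We use induction on $n$. Since $\nu\ge1$, there is nothing to prove for $n=1$. Suppose that $K_X\cdot L^\nu A^{n-\nu-1}\le0$.\\

\underline{Claim 1.} $K_X$ is $L$-small.\\

\noindent\textit{Proof of the claim}. By Lemma \ref{infty}, $P=RL+\delta A$ has Seshadri constant $>n+1$ at a smooth point if $R\gg0$. A Wronskian of order $(n+1)k$ of sections of $kP$ shows that $K_X+P$ is $\Q$-effective. So $-K_X$ is $L$-small, and Lemma \ref{small} applies.\\

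Let $\lambda=a/b$, with $a,b$ positive integers, be the minimum of $\nu(L,W)/\dim W$ over the covering subvarieties $W\subset X$ of positive dimension. Then $0<\lambda\le\nu/n<1$. Fix an integer $c>1/c_n$. For integers $t\to\infty$ put
\[ P=P(t)=rL+\delta A,\qquad r=ct^{b-a},\quad\delta=ct^{-a}. \]
If $W$ is covering of dimension $d$, then
\begin{equation}\label{deg}
P^d\cdot W=c^d\sum_{j\le\nu(L,W)}\binom dj t^{jb-da}\,L^jA^{d-j}\cdot W\ \ge\ c^d.
\end{equation}
This degree is bounded if $\nu(L,W)=\lambda d$. By Corollary \ref{asym}, $\eps(P;x)>1$ for $t\gg0$ and general $x$.\\

\underline{Claim 2.} Every covering $F$ with $0<d=\dim F<n$ has $\nu(L,F)>\lambda d$. Consequently $\lambda=\nu/n$, and $P^n$ is bounded.\\

\noindent\textit{Proof of the claim}. Suppose that $\nu'=\nu(L,F)=\lambda d$. Cutting the parameter space by general hyperplanes, we may assume that the family of $F$ has total dimension $n$. By Claim 1 there are pairs with $K_X+\Delta_i\sim_\Q R_iL+A/i$ for $i\ge1$. By Lemma \ref{family}, a very general member $F$ satisfies
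\[ K_{\bar F}\cdot L^{\nu'}A^{d-\nu'-1}\le(1/i+Cct^{-a})\,L^{\nu'}A^{d-\nu'}\cdot F \]
for all $i$ and all large $t$. So the left side is $\le0$. As $\nu'<d$, this contradicts the induction hypothesis.\\

Let $Z$ be as in \S2. The divisor $\Lambda=\xi+L_1+L_2$ is strictly nef, and $A_Z=\Lambda+A_1+A_2$ is ample.\\

\underline{Claim 3.} Some covering $W\subset Z$ of positive dimension has $\nu(\Lambda,W)\le\lambda\dim W$.\\

\noindent\textit{Proof of the claim}. By Corollary \ref{asym}, $K_X\cdot P^{n-1}\le O(1/r)$. So Proposition \ref{upper} bounds the Seshadri constants of
\[ \cP=P_1+P_2+r\xi=(r-\delta)\Lambda+\delta A_Z \]
as $t\to\infty$. By Claim 1 and the formula for $K_Z$, the divisor $K_Z$ is $\Lambda$-small. Hence Corollary \ref{asym} applies to $(Z,\Lambda)$. If the claim were false, the expansion in (\ref{deg}) would show that the $\cP$-degrees of all covering subvarieties tend to infinity uniformly. Then so would the Seshadri constant at a very general point.\\

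\underline{Claim 4.} Let $Y\subset Z$ be a subvariety of dimension $n$ which meets $Z^\circ$, dominates one factor $X$, and has $\nu(\Lambda,Y)\le\nu$. Then $Y\subset Z^\circ$. In particular $L_1\sim\xi\sim L_2$ on $Y$, so both projections $Y\to X$ are finite.\\

\noindent\textit{Proof of the claim}. Say $p_1(Y)=X$. Let $K$ be a normal closure of $\Bbbk(Y)/\Bbbk(X)$, with automorphism group $\Gamma$. The conjugate embeddings of $\Bbbk(Y)$ define a $K$-point of $\prod_{g\in\Gamma}Y$. Let $\tilde Y$ be the normalization in $K$ of its closure, with projections $\pi_g:\tilde Y\to Y$. The quotient by $\Gamma$, followed by a purely inseparable morphism, is a finite morphism $h:\tilde Y\to X'$. Here $X'$ is normal and projective, with a birational morphism $\mu:X'\to X$. There are $\Q$-Cartier divisors $L'$ and $E\ge0$ on $X'$ with
\[ h^*L'=\sum_g\pi_g^*\Lambda,\qquad h^*E=\sum_g\pi_g^*(D_1+D_2). \]
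Then $L'$ is strictly nef, and $L'-L$ and $2L'\pm E$ are nef. By Lemma \ref{nu}(ii), $\nu(L',X')=\nu$. We must show that $E=0$.

A $\mu$-exceptional prime divisor $S$ has $\nu(L,S)\le\nu-1$, by Lemma \ref{nu}(i) applied to $S\to\mu(S)$ and $M=L'$. So $S$ is $L$-small by Lemma \ref{small}. With Claim 1 this shows that $K_{X'}$ is $L$-small, and hence $L'$-small. Choose $\Delta_i'\ge0$ with $K_{X'}+\Delta_i'\sim_\Q R_iL'+A'/i$, where $A'$ is ample.

Suppose $E\ne0$. Let $s_i\in\Q$, possibly negative, be the least number such that every component of $E$ has coefficient $\ge1$ in $\Delta'_i+s_iE$. This divisor is effective, and some fixed component $S$ of $E$ has coefficient exactly $1$ for infinitely many $i$. The different is effective (\cite{Kollar}, Proposition 4.5), so for these $i$
\[ K_{\bar S}\preceq R_iL'+A'/i+s_iE. \]
Put $\nu'=\nu(L',S)$. Since $2L'\pm E$ are nef, we have $E\cdot L'^\nu A'^{n-\nu-1}=0$, and so $\nu'\le\nu-1<\dim S$. For the same reason $E\cdot L'^{\nu'}A'^{n-\nu'-2}\cdot S=0$. Letting $i\to\infty$ gives $K_{\bar S}\cdot L'^{\nu'}A'^{n-\nu'-2}\le0$. This contradicts the induction hypothesis.\\

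\underline{Claim 5.} In Claim 3, $\dim W=n$ and $p_1(W)=X$.\\

\noindent\textit{Proof of the claim}. We may take $W$ very general in its family. Let $e\in\{0,1\}$ be the relative dimension of $W\to\pi(W)$. Put $V_1=p_1(W)$, and let $V_2\subset X$ be the component, through a very general point, of a fibre of $\pi(W)\to V_1$. Both $V_i$ are covering. By Lemma \ref{nu}(i),
\[ \lambda(\dim V_1+\dim V_2+e)\ge\nu(\Lambda,W)\ge\nu(L,V_1)+\nu(L,V_2)+e. \]
By Claim 2, $e=0$ and each $V_i$ is a point or $X$. Suppose $V_2=X$. Then a component $Y$ of a general fibre of $W\to V_1$ has dimension $n$, and Lemma \ref{nu}(i) gives $\nu(\Lambda,Y)\le\lambda\dim W-\nu(L,V_1)=\nu$. But $p_2(Y)=X$ and $p_1(Y)$ is a point, contradicting Claim 4. So $V_2$ is a point and $V_1=X$.\\

Since the family of $W$ covers $Z$, the images $\pi(W)$ move. Choose a one-parameter subfamily through a general member in which they still move. Let $\mathcal W\subset Z\times T$ be its flat closure over a smooth projective curve $T$. Let $\cY$ be the normalization of the Stein factorization of $\mathcal W\to X\times X\times T$. Then $L_1+L_2$ is strictly nef on the fibres of $\cY\to T$.

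The ratio $u$ of the equations of $D_1$ and $D_2$ is a rational section of $L_2-L_1$. Its divisor $B$ on $\cY$ is vertical over $T$, because the general fibre of $\mathcal W$ lies in $Z^\circ$ by Claim 4.\\

\underline{Claim 6.} $B$ is numerically trivial on every fibre $\cY_0$ of $\cY\to T$.\\

\noindent\textit{Proof of the claim}. First let $Y_0$ be a component of $\cY_0$ with $p_1(Y_0)=X$; there is at least one. Let $\tau$ be a local parameter of $T$, and put $l=\ord_{Y_0}u$ and $m=\ord_{Y_0}\tau$. Adjoin $\tau^{1/m}$ to $\Bbbk(T)$. Translate the family by the $\mathbb G_m$-action, so that $u$ becomes $u\tau^{-l/m}$, and take the flat closure. The centre $Y$ of an extension of $\ord_{Y_0}$ meets $Z^\circ$, and has the same image in $X\times X$ as $Y_0$. So it is a component of the limit fibre, and $\nu(\Lambda,Y)\le\nu$. By Claim 4, $L_1\equiv L_2$ on $Y_0$. In particular $p_1$ is finite on $Y_0$.

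The fibre $\cY_0$ is connected in codimension one. Indeed, $n-1$ general hyperplanes cut $\cY$ in an irreducible surface whose general fibre over $T$ is irreducible, so all its fibres are connected. Suppose that some component does not dominate the first factor. Then one such component $Y_1$ meets some $Y_0$ as above in dimension $n-1$. Hence $\dim p_1(Y_1)=n-1$, and strict nefness gives
\[ (L_2-L_1)\cdot A_1^{n-1}\cdot Y_1=L_2\cdot A_1^{n-1}\cdot Y_1>0. \]
The same number is $\ge0$ on the other nondominant components, and is $0$ on the dominant ones. This contradicts $B\cdot A_1^{n-1}\cdot\cY_0=0$. So every component is dominant, which proves the claim.\\

By Claim 6 and the connectedness of the fibres, $B$ is a rational combination of fibres. So $B$ or $-B$ is nef. But the image of $\cY$ in $X\times X$ has dimension $n+1$. It therefore contains a curve contracted by $p_1$, on which $L_2-L_1$ is positive, and a curve contracted by $p_2$, on which $L_2-L_1$ is negative. This contradiction proves the theorem.
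\end{proof}

\section{Proof of the Main Theorem}

It remains to pass from bigness to ampleness. Lemma \ref{adj} will handle conditions (a) and (b), and the next lemma handles (c). For strongly $F$-regular pairs it is contained in \cite{CTX}.

\begin{lem}\label{klt}
Let $(X,\Delta)$ be a projective pair satisfying \textup{(c)} of Definition \ref{mild} along $V$. Let $L$ be a strictly nef and big Cartier divisor such that $aL-(K_X+\Delta)$ is nef for some $a>0$. Then $L|_V$ is big.
\end{lem}

\begin{proof}
Suppose that $\nu=\nu(L,V)<\dim V$. Let $\cO$ be the local ring along $V$. Take a log resolution $Y\to\operatorname{Spec}\cO$, and let $K_Y+\Delta_Y$ be the pull-back of $K_X+\Delta$. If $\Delta_Y^+$ is the positive part of $\Delta_Y$, then $(Y,\Delta_Y^+)$ is strongly $F$-regular. This persists when a small effective $\Q$-Cartier divisor is added to $\Delta$. As $L$ is big, we may therefore assume that $aL-(K_X+\Delta)-2\eta A$ is ample for some $a,\eta>0$. After a further small perturbation, $(q-1)(K_X+\Delta)$ is Cartier for some $q=p^e$ (cf. \cite{CTX}, Lemma 4.1).

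The pair now defines a map $\phi:F^e_*\cO_X((1-q)(K_X+\Delta))\to\cO_X$, which we extend to the function field. Locally on $Y$ we have $\phi=\psi(g^{-1}\cdot)$, where $g\in\cO_Y$ and $\psi$ is the surjective map attached to $\Delta_Y^+$. Thus $1\in\phi(\cO_Y)$ locally. This remains true on a model dominating $Y$, which we take to be the blow-up of an ideal $0\ne\fd\subset\cO$. By Serre vanishing there, $\fd^N\subset\phi(\fd^{qN})$ for all $N\gg0$. Iterating,
\begin{equation}\label{iter}
\fd^N\subset\phi^i(\fd^{q^iN})\qquad(N\gg0,\ i\ge1).
\end{equation}
Write $\fb(D)$ for the base ideal of $|D|$, and put
\[ \theta=\sup\{j/k:\ \fd^k\subset\fb(RL-jA)\cO\ \text{for some }R\}\ge0. \]

\underline{Claim.} $\theta<\infty$.\\

\noindent\textit{Proof of the claim}. On the normalized blow-up of $V$, let $G$ be the Cartier divisor defined by $\mathcal I_V$, and let $H$ be ample. Let $S_1,S_2,\dots$ be the components of $G$ dominating $V$. Choose an effective Cartier divisor $G'$ which contains no $S_i$ and dominates the rest of $G$.

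For $D\in|RL-jA|$ with $j>0$, let $b$ be the minimum of $\ord_{S_i}D/\ord_{S_i}G$. Then $D-bG+bG'$ is effective and does not contain some $S_i$. Intersect it with $S_i\cdot L^\nu H^{n-2-\nu}$. The divisor $L$ contributes $0$, and $A$ contributes a positive number. Hence $b\ge cj$ for a constant $c>0$. Therefore $\theta\le\ord_{S_1}(\fd)/c$.\\

Choose integers $N\gg0$ and $j$ with $j-\eta<N\theta\le j$. Then choose $k$ and $M=R_0L-j_0A$ such that $\fd^k\subset\fb(M)\cO$ and $j-Nj_0/k<\eta$. Fix a closed point $x\in V$, and let $\fm=\fm_x$ have $m$ generators. Put
\[ D=RL-jA,\qquad P=D-\tfrac NkM-(K_X+\Delta). \]
The divisor $P-(R-NR_0/k-a)L-\eta A$ is ample. By Lemma \ref{infty} we can fix $R$ with $\eps(P;x)>m+2$.

Let $Q=q^i\gg0$ and $l=\lfloor QN/k\rfloor$. The Cartier divisor
\[ P'=QD-lM-(Q-1)(K_X+\Delta) \]
differs from $QP$ by one of finitely many divisors. By Serre vanishing on the blow-up of $x$, its sections surject onto $\cO_x/\fm^{(m+2)Q}$, and hence onto $\cO_x/(\fm^2)^{[Q]}$. Let $\fc\subset\cO_X$ be the image of $\fb(M)^l$ under $\phi^i$. By (\ref{iter}), $\fd^N\subset\fc\cO$. Applying $\phi^i$ to products of $l$ sections of $M$ with a section of $P'$, we see that
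\[ H^0(X,\fc(D))\to\fc/\fm^2\fc \]
is surjective.

Blow up the ideal generated by these sections, which equals $\fc$ near $x$. Let $D'$ be the resulting free divisor, and $\Sigma$ the fibre over $x$. Then $D'$ is ample on $\Sigma$, and the sections lying in $\fm\fc$ cut out $\Sigma$ in a neighbourhood. So $|D'|$ contracts no curve meeting $\Sigma$, and its Stein factorization is an isomorphism near $\Sigma$. Therefore $hD'-A$ is free along $\Sigma$ for some $h>0$.

It follows that $\fd^{Nh}$ is integral over $\fb=\fb(hD-A)\cO$. So $\fd^{Nhs}\subset\fb^{s-s_0}$ for a fixed $s_0$ and all large $s$. This gives $\theta\ge(hj+1)/(Nh)>j/N$, a contradiction.
\end{proof}

\begin{prop}\textbf{\textup{\cite{Birkar}}}\label{Nakamaye}
Let $L$ be a nef divisor on a projective variety over any field. Its augmented base locus $\mathbf B_+(L)$ is the union of the subvarieties $V$ of positive dimension on which $L$ is not big.
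\end{prop}

The Main Theorem is the following theorem for $L$ a multiple of $-(K_X+\Delta)$.

\begin{thm}\label{main}
Let $(X,\Delta)$ be a projective pair, and $L$ a strictly nef Cartier divisor such that $aL-(K_X+\Delta)$ is nef for some $a>0$. Then $L$ is big. It is ample if $(X,\Delta)$ is mild along every subvariety of dimension $\ge2$.
\end{thm}

\begin{proof}
If $\nu=\nu(L,X)<n$, then $K_X\cdot L^\nu A^{n-\nu-1}\le aL^{\nu+1}A^{n-\nu-1}=0$, contradicting Theorem \ref{num}. So $L$ is big.

Suppose that $L$ is not ample, and let $V\subsetneq X$ be a component of $\mathbf B_+(L)$. By Proposition \ref{Nakamaye}, $\nu'=\nu(L,V)<d=\dim V$. Strict nefness gives $d\ge2$, so the pair is mild along $V$. Lemma \ref{klt} excludes condition (c).

For suitable $k$ and $R$, the base locus of $M=k(RL-A)$ is $\mathbf B_+(L)$. So Lemma \ref{adj} gives
\[ K_{\bar V}\cdot L^{\nu'}A^{d-\nu'-1}\le(aL+tM)\cdot L^{\nu'}A^{d-\nu'-1}\cdot V\le0. \]
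This contradicts Theorem \ref{num} on $\bar V$.
\end{proof}

The hypothesis cannot be dropped along surfaces. In particular, the theorem of \cite{Liu} on normal 3-folds does not extend to dimension $4$.

\begin{exa}\label{example}
Over $\mathbb C$, let $S\to C$ be Mumford's ruled surface, where $C$ has genus $\ge2$. Its tautological divisor $L$ is strictly nef with $L^2=0$. On $T=S\times C$ the divisor $H=2(K_T+3L)$ is ample. Let $\tilde X=\mathbb P_T(\cO\oplus\cO(H))$, with tautological divisor $\zeta$ and section $T_0\sim\zeta-H$. Then $\zeta$ is semiample, and it is trivial exactly on the curves in $T_0$.

Together with the projection to $S$, it defines a birational contraction $\tilde X\to X$ onto a normal 4-fold. This contracts $T_0$ to a surface and is an isomorphism elsewhere. From
\[ K_{\tilde X}+\tfrac32T_0\sim_\Q-\tfrac12\zeta-3L \]
we get $-K_X\sim_\Q\frac12\zeta+3L$. This divisor is strictly nef, but it is not ample on the image of $T_0$.
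\end{exa}

Finally, Theorem \ref{main} answers Serrano's question in every characteristic.

\begin{thm}
Let $X$ be a smooth projective variety of dimension $n$ and $L$ a strictly nef Cartier divisor. Then $K_X+tL$ is ample for every $t>n+1$.
\end{thm}

\begin{proof}
By Mori's cone theorem \cite{Mori}, each $K_X$-negative extremal ray contains a curve $C$ with $-K_X\cdot C\le n+1$. So $K_X+(n+1)L$ is nef. For rational $t>n+1$, the divisor $M=K_X+tL$ is then strictly nef, and $M-K_X$ is nef. By Theorem \ref{main}, $M$ is ample. The case of real $t$ follows by convexity.
\end{proof}

\end{document}
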